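\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LC}{\mathit{LC}}

\title{Simultaneous Tracy--Widom asymptotics for the longest\\ common subsequence of random words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the length of the longest common subsequence of two independent random words of size $n$ over an alphabet of size $m=m(n)$. For uniform letters and $n^{1/2+\delta}\le m=o(n^2)$, this length, centered at $2n/(\sqrt m+1)$ and divided by $n^{1/3}m^{-1/6}$, converges to the Tracy--Widom law of the GUE. We also show that the Chv\'atal--Sankoff constants satisfy $\gamma_m=2/(\sqrt m+1)+O(m^{-3/2+\delta})$. Both results extend to non-uniform letters under a bound on the highest probability, and there the exponent $1/2$ cannot be lowered. The proofs rest on a non-asymptotic comparison with a model of independent matches.
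\end{abstract}

\section{Introduction and results}

Let $X_1\cdots X_n$ and $Y_1\cdots Y_n$ be two words whose $2n$ letters are independent and identically distributed on a finite alphabet, and let $\LC_n$ be the length of their longest common subsequence. Call a cell $(i,j)$ a \emph{match} if $X_i=Y_j$, and call a set of matches a \emph{chain} if it is strictly increasing in both coordinates. Then $\LC_n$ is the size of a largest chain. By superadditivity, $\E\LC_n/n$ converges \cite{CS}. For uniform draws from $m$ letters the limit is the Chv\'atal--Sankoff constant $\gamma_m$, whose value is not known for any $m\ge2$.

Much more is known about a single word. Its longest increasing subsequence is the top row of a Robinson--Schensted--Knuth Young diagram, and for a fixed alphabet the shape of this diagram converges to the spectrum of the traceless GUE \cite{Jo2,TW}. When $n$ and $m$ grow together, Breton and Houdr\'e \cite{BH} obtained Tracy--Widom limits, and Houdr\'e and Ma \cite{HM} showed that the large deviations are also those of the GUE. Both papers compare the word with a solvable model, by strong approximation.

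We take up these simultaneous asymptotics for two words. No exact formula is available here. Moreover, the matches, about $n^2/m$ in number, are strongly dependent, since $2n$ letters determine them all. The natural solvable model is the \emph{Bernoulli matching model}, in which the cells of an $n_1\times n_2$ array are matches independently, with probability $q$. We write $B_q(n_1,n_2)$ for the size of its largest chain.

Let us recall what is known. Kiwi, Loebl and Matou\v sek \cite{KLM} proved the conjecture of Sankoff and Mainville that $\sqrt m\,\gamma_m\to2$. Sepp\"al\"ainen \cite{Se} computed the constant of the Bernoulli model, which for $q=1/m$ is $2/(\sqrt m+1)$, and Tracy--Widom fluctuations for that model were found in \cite{MN,PS}. The value $2/(\sqrt2+1)$ was once proposed for $\gamma_2$ (the Arratia--Steele conjecture, see \cite{St}), but it is too large \cite{Lu}. Simulations nevertheless indicate that the two models become close as $m$ grows \cite{BdM}. The fluctuations of $\LC_n$ for fixed alphabets are studied in \cite{LM,HI}. It is also noted in \cite{HI} that for two uniform \emph{permutations}, where no letter is repeated, a Tracy--Widom limit follows from \cite{BDJ}.

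Our first result allows each letter to occur almost $\sqrt n$ times in each word. Below, $F_2$ is the Tracy--Widom distribution function of the GUE.

\begin{theorem}\label{T1}
In the uniform case, let $n\to\infty$ with $m=o(n^2)$ and $m\ge n^{1/2+\delta}$ for some $\delta>0$. Then, for every $x\in\mathbb R$,
\[
\lim_{n\to\infty}\PP\left(\frac{\LC_n-2n/(\sqrt m+1)}{n^{1/3}m^{-1/6}}\le x\right)=F_2(x).
\]
\end{theorem}

\begin{remark}
The condition $m=o(n^2)$ is necessary, since the expected number of matches has to diverge. The centering may be replaced by $2n/\sqrt m$ only if $m/n^{4/5}\to\infty$.
\end{remark}

The same method sharpens the theorem of \cite{KLM}.

\begin{theorem}\label{T2}
For every $\delta>0$ there is a constant $C$ such that, for all $m\ge2$,
\[
\left|\gamma_m-\frac{2}{\sqrt m+1}\right|\le Cm^{-3/2+\delta}.
\]
In other words, $\gamma_m=2m^{-1/2}-2m^{-1}+O(m^{-3/2+\delta})$.
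\end{theorem}

Now let the letters have probabilities $(p_a)$, which may depend on $n$. The role of the alphabet size is played by the real number $m$ below, and $\theta$ measures the departure from uniformity:
\begin{equation}\label{mtheta}
m=\Big(\sum_a p_a^2\Big)^{-1},\qquad \theta=m^2\sum_a p_a^3 .
\end{equation}
We assume that, for a fixed $K\ge1$,
\begin{equation}\label{pmax}
\max_a p_a\le K/m .
\end{equation}
Then $1\le\theta\le K$, and $\theta=1$ for uniform letters.

\begin{theorem}\label{T3}
In the non-uniform case, assume \eqref{pmax} and let $\delta>0$.

\textup{(i)} If $n\to\infty$ with $n^{1/2+\delta}\le m=o(n^2)$, then, for every $x\in\mathbb R$,
\[
\lim_{n\to\infty}\PP\left(\frac{\LC_n-2n/(\sqrt m+\theta)}{n^{1/3}m^{-1/6}}\le x\right)=F_2(x).
\]

\textup{(ii)} For each fixed law $(p_a)$, the constant $\gamma=\lim_n\E\LC_n/n$ satisfies
\[
\left|\gamma-\frac2{\sqrt m+\theta}\right|\le C(K,\delta)\,m^{-3/2+\delta}.
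\]
\end{theorem}

The exponent $1/2$ in Theorem~\ref{T3}(i) is optimal: for smaller alphabets, the fluctuations are of a larger order.

\begin{theorem}\label{T4}
Assume \eqref{pmax}, and let $n\to\infty$ with $\theta\ge1+\delta$ and $n^{\delta}\le m\le n^{1/2-\delta}$ for some $\delta>0$. Then, for every $\rho>0$,
\[
\sup_{x\in\mathbb R}\PP\big(|\LC_n-x|\le n^{1/2-\rho}m^{-1/2}\big)\longrightarrow0 .
\]
In particular, $(\LC_n-x_n)/(n^{1/3}m^{-1/6})$ is not tight for any choice of $x_n$.
\end{theorem}

\begin{remark}
We do not identify the limit law in Theorem~\ref{T4} or in the window $m=n^{1/2+o(1)}$. For uniform letters, we leave open whether the Tracy--Widom limit persists below $m=\sqrt n$ with another centering.
\end{remark}

These statements follow from two non-asymptotic bounds, which hold for general matching rules. Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent random elements, and let the $U_{ij}$ be i.i.d.\ uniform on $[0,1]$ and independent of them. Given a measurable function $W$ with values in $[0,1]$, set
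\[
M_{ij}=\one\{U_{ij}<W(X_i,Y_j)\},\qquad 1\le i,j\le n .
\]
The cell in row $i$ and column $j$ is a match if $M_{ij}=1$. We identify $M$ with its set of matches, and write $L(M)$ for the size of a largest chain. We call $M$ \emph{$(m,K)$-regular} if the $Y_j$ are identically distributed and, for all $i,j$,
\begin{equation}\label{reg}
\E M_{ij}=\frac1m,\qquad \E(M_{ij}\mid X_i)\le\frac Km,\qquad \E(M_{ij}\mid Y_j)\le\frac Km .
\end{equation}
Words satisfying \eqref{pmax} give such an array, with $W(x,y)=\one\{x=y\}$.

\begin{theorem}\label{T5}
Let $M$ be $(m,K)$-regular, with the $X_i$ also identically distributed, and let $m\ge K^2$ and $n\le m^A$. Set
\[
\theta_1=m^2\,\E\big[\E(M_{11}\mid X_1)^2\big],\qquad
\theta_2=m^2\,\E\big[\E(M_{11}\mid Y_1)^2\big],\qquad q=\frac{\theta_1\theta_2}{m}.
\]
Let $n_1\sim\mathrm{Bin}(n,1/\theta_1)$ and $n_2\sim\mathrm{Bin}(n,1/\theta_2)$ be independent of each other and of the Bernoulli model. Then, for every $\delta>0$ and every $1$-Lipschitz $\varphi:\mathbb Z\to\mathbb R$,
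\[
\big|\E\varphi(L(M))-\E\varphi(B_q(n_1,n_2))\big|\le C(K,A,\delta)\,n\,m^{-3/2+\delta}.
\]
\end{theorem}

In particular, for uniform letters and $m\ge n^{2/3+\delta}$, the total variation distance between the laws of $\LC_n$ and $B_{1/m}(n,n)$ tends to zero.

The second bound is geometric. A \emph{route} is a lattice path from $(0,0)$ to $(n,n)$ with steps $(1,0)$, $(0,1)$ and $(1,1)$, where a diagonal step ending at $(i,j)$ is allowed only if $(i,j)$ is a match. The diagonal steps of a route form a chain, and every chain arises in this way. A chain of size at least $L(M)-r$ is called \emph{$r$-optimal}, and so is any of its routes. Let $N_r(M)$ be the set of lattice points visited by $r$-optimal routes. Let $Z_r(M)$ be the largest number of points of $N_r(M)$ on a horizontal or vertical line.

\begin{theorem}\label{T6}
Let $M$ be $(m,K)$-regular, with $n\le m^A$. Then, for every integer $r\ge0$ and all $\delta,\tau>0$,
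\[
\PP\big(Z_r(M)>m^{1/2+\delta}\big)\le C(K,A,r,\delta,\tau)\,m^{-\tau}.
\]
\end{theorem}

Consecutive matches of one largest chain are typically about $\sqrt m$ apart. So Theorem~\ref{T6} says that, up to a factor $m^\delta$, all the nearly optimal routes together occupy no more of a line than a single gap does.

Theorem~\ref{T5} is proved by replacing one row at a time, as in Lindeberg's method (see \cite{Ch1}). Theorem~\ref{T6} controls the error for the intermediate arrays, which are not solvable. Its proof combines a local approximation by random permutations, an idea of \cite{KLM}, with a modification argument of the kind used in percolation. Theorem~\ref{T4} is proved by a small change of the law of the letters, in the spirit of \cite{LM,Ch2}. The facts we need about the Bernoulli model are in the Appendix.

Throughout, $c$ and $C$ are positive constants that depend only on the fixed parameters, and never on $m$, $n$ or the array. We may and do assume that $m$ is large.

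\section{Proof of Theorem \ref{T1}, Theorem \ref{T2} and Theorem \ref{T3}}

The first two theorems are the case $\theta=1$ of Theorem~\ref{T3}, which we deduce here from Theorem~\ref{T5}. For words, $\theta_1=\theta_2=\theta$ and $\sqrt q=\theta/\sqrt m$.

\begin{proof}[Proof of Theorem \ref{T3}(i)]
Let $\sigma=n^{1/3}m^{-1/6}$, so that $\sigma\to\infty$. There is $\delta'>0$ with $n\le m^{2-\delta'}$, and
\[
\frac{n\,m^{-3/2+\delta'/3}}{\sigma}=\Big(\frac n{m^2}\Big)^{2/3}m^{\delta'/3}\le m^{-\delta'/3}\longrightarrow0 .
\]
By Theorem~\ref{T5}, it is therefore enough to prove the limit for $B_q(n_1,n_2)$ in place of $\LC_n$.

Let $n_\pm=\lfloor n/\theta\pm\sqrt n\log n\rfloor$. With probability tending to one,
\[
B_q(n_-,n_-)\le B_q(n_1,n_2)\le B_q(n_+,n_+).
\]
Moreover $q\to0$, $(n_\pm\sqrt q)^{1/3}\sim\sigma$, and
\[
\frac{2n_\pm\sqrt q}{1+\sqrt q}=\frac{2n}{\sqrt m+\theta}+O\big(\sqrt{n/m}\,\log n\big).
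\]
The last error is $o(\sigma)$, because $\sqrt{n/m}/\sigma=(n/m^2)^{1/6}\le n^{-\delta/3}$. Lemma~\ref{LA} of the Appendix, applied to $n_-$ and to $n_+$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
We need the rate of convergence of Alexander \cite{Al} and Rhee \cite{Rh}, with an absolute constant, and we recall the argument. Consider any array in which $W$ is symmetric and all the $X_i$ and $Y_j$ have the same law. Let $\lambda(a,b)$ be the expected size of a largest chain in a block of $a$ rows and $b$ columns. By symmetry and superadditivity, $\lambda(a,n-a)\le\lambda(n,n)/2$.

After at most three matches are discarded, a chain in the $2n\times2n$ array splits into four chains, each lying in a block whose sides add up to $n$. There are $O(n^3)$ such blocks. The size of the largest chain in one of them changes by at most one when a single $Y_j$, or a single $(X_i,(U_{ij})_j)$, is changed. The bounded differences inequality and a union bound thus give
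\[
\lambda(2n,2n)\le2\lambda(n,n)+C\sqrt{n\log n},\qquad n\ge2,
\]
with $C$ absolute. Iterating this bound, and using superadditivity,
\begin{equation}\label{rate}
0\le\lim_{k\to\infty}\frac{\lambda(k,k)}k-\frac{\lambda(n,n)}n\le C\sqrt{\frac{\log n}n}.
\end{equation}

This applies to $\LC_n$. It also applies to $B_q(n_1,n_2)$, which corresponds to $W(x,y)=qxy$ with $X_i$ and $Y_j$ Bernoulli of parameter $1/\theta$. By \eqref{sepp} and the law of large numbers for $n_1$ and $n_2$, the limit in the second case is
\[
\frac1\theta\cdot\frac{2\sqrt q}{1+\sqrt q}=\frac2{\sqrt m+\theta}.
\]
Now take $n=\lfloor m^4\rfloor$, and combine \eqref{rate} for both models with Theorem~\ref{T5} for $\varphi(x)=x$.
\end{proof}

\section{Proof of Theorem \ref{T4} and Theorem \ref{T5}}

Both proofs use an expansion in the matches of a single row. Theorem~\ref{T6} is assumed here and is proved in the next section.

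Let $M$ be $(m,K)$-regular with $n\le m^A$. Fix a row $t$ and a $1$-Lipschitz function $\varphi$. For a set $T$ of columns, let $M^T$ be obtained from $M$ by erasing all matches in row $t$ and in the columns of $T$. Thus in $M^\emptyset$ only row $t$ is erased. If $M'$ has no match in row $t$, call a column $j$ \emph{pivotal} for $M'$ when $L(M'\cup\{(t,j)\})=L(M')+1$, and set
\[
G_T(M')=\big(\varphi(L(M')+1)-\varphi(L(M'))\big)\,\one\{\text{every }j\in T\text{ is pivotal for }M'\}.
\]
Finally, write
\[
g_T=G_T(M^\emptyset),\qquad \tilde g_T=G_T(M^T),\qquad M_{tT}=\prod_{j\in T}M_{tj}.
\]
Note that $\tilde g_T$ is independent of $(X_t,(Y_j,U_{tj})_{j\in T})$.

A chain has at most one cell in row $t$. Hence $L(M)=L(M^\emptyset)+\one\{S\ge1\}$, where $S$ counts the matches of row $t$ in columns pivotal for $M^\emptyset$. By the Bonferroni inequalities, for $k=1,2$,
\begin{equation}\label{bonf}
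\Big|\varphi(L(M))-\varphi(L(M^\emptyset))-\sum_{1\le|T|\le k}(-1)^{|T|-1}g_TM_{tT}\Big|\le\sum_{|T|=k+1}|g_T|M_{tT}.
\end{equation}

\begin{lemma}\label{L31}
For $k=1,2,3$ and $\delta>0$,
\[
\sum_{|T|=k}\E\big[|g_T|M_{tT}\big]\le Cm^{-k/2+\delta},\qquad
\sum_{|T|=k}\E\big[|g_T-\tilde g_T|M_{tT}\big]\le Cm^{-(k+1)/2+\delta}.
\]
\end{lemma}

\begin{proof}
Fix $T$ with $|T|=k$, and let $\tilde N=N_3(M^T)$. Let $j\in T$, and consider a chain of $M^\emptyset\cup\{(t,j)\}$ of size at least $L(M^T)$. It has at most three cells in the columns of $T$. In a route of this chain, replace each of the corresponding diagonal steps by two unit steps. The result is a $3$-optimal route of $M^T$. Hence every cell of the chain lies in $\tilde N$. This has two consequences.

First, $g_T=\tilde g_T=0$ unless $\{t\}\times T\subset\tilde N$.

Second, $g_T=\tilde g_T$ unless $M^\emptyset$ has a match $(i,j)\in\tilde N$ with $j\in T$. Indeed, if there is no such match, then $L(M^\emptyset)=L(M^T)$, and $L(M^\emptyset\cup\{(t,j)\})=L(M^T\cup\{(t,j)\})$ for all $j\in T$.

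Now condition on all the variables except $X_t$, the $Y_j$ with $j\in T$, and the $U$'s of row $t$ and of the columns of $T$. This determines $\tilde N$. By \eqref{reg}, the conditional probability that $M_{tT}=1$ is at most $(K/m)^k$. For $i\ne t$ and $j\in T$, the conditional probability that $M_{tT}M_{ij}=1$ is at most $(K/m)^{k+1}$. To see this, integrate first the $Y_{j'}$ with $j'\in T\setminus\{j\}$, then $X_t$, and then $Y_j$.

Since $M^T\subset M$ and $L(M)\le L(M^T)+4$, we have $\tilde N\subset N_7(M)$. Summing over $T$, the two sums in the lemma are therefore at most
\[
(K/m)^k\,\E Z_7(M)^k\qquad\text{and}\qquad 2k\,(K/m)^{k+1}\,\E Z_7(M)^{k+1},
\]
respectively. Theorem~\ref{T6} and the bound $Z_7(M)\le n+1$ give $\E Z_7(M)^l\le Cm^{l/2+\delta}$ for $l\le4$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
Let $e(y)=\E W(X_1,y)$, and note that $1\le\theta_1,\theta_2\le K$. Add two symbols $*$ and $\circ$ to the state space of the $X_i$, and extend $W$ by
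\[
W(*,y)=\theta_1e(y),\qquad W(\circ,y)=0 .
\]
This is allowed, since $\theta_1e(Y_j)\le K^2/m\le1$. Call row $i$ \emph{old} if $X_i$ has its original law. Call it \emph{new} if $X_i=*$ with probability $1/\theta_1$, and $X_i=\circ$ otherwise. Every array made of old and new rows is $(m,K)$-regular. Moreover, whether row $t$ is old or new,
\begin{equation}\label{match}
\E(M_{tj}\mid Y_j)=e(Y_j),\qquad \E[M_{tj}M_{tj'}]=\frac{\theta_1}{m^2}\quad(j\ne j').
\end{equation}
By \eqref{bonf} with $k=2$, Lemma~\ref{L31} and \eqref{match}, any such array satisfies
\[
\E\varphi(L(M))=\E\varphi(L(M^\emptyset))+\sum_j\E\big[g_{\{j\}}e(Y_j)\big]-\frac{\theta_1}{m^2}\sum_{|T|=2}\E\tilde g_T+O(m^{-3/2+\delta}).
\]
The three explicit terms on the right do not depend on the type of row $t$. Making the rows new one at a time thus changes $\E\varphi(L(M))$ by at most $Cnm^{-3/2+\delta}$ in all.

In the resulting array the $X_i$ are again identically distributed, with $\E(M_{ij}\mid X_i)=(\theta_1/m)\one\{X_i=*\}$ and $\E(M_{ij}\mid Y_j)=e(Y_j)$. Apply the same replacement to its transpose. In the final array, each row carries the symbol $*$ with probability $1/\theta_1$, and each column with probability $1/\theta_2$, all independently. Cells whose row and column both carry $*$ are matches independently, with probability $\theta_1\theta_2/m$, and there are no other matches. The size of its largest chain has the law of $B_q(n_1,n_2)$.
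\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We may assume that $\rho<1/4$. Let $I$ be a set of integers with $|I|\le3n^{1/2-\rho}m^{-1/2}$, and let $\varphi(x)=|I\cap(-\infty,x)|$. Then $0\le\varphi\le|I|$ and $\varphi(x+1)-\varphi(x)=\one\{x\in I\}$.

Let $\psi(a)=mp_a-1$. Then $|\psi|\le K$ and, by \eqref{mtheta},
\[
\sum_ap_a\psi(a)=0,\qquad \sum_ap_a\psi(a)^2=\theta-1,\qquad \sum_ap_a^2\psi(a)=\frac{\theta-1}m .
\]
Fix $\varepsilon\in(0,1)$. For $0\le s\le\varepsilon/\sqrt n$, let $\PP_s$ give the $X_i$ the law $p_a(1+s\psi(a))$, and leave the law of the $Y_j$ unchanged. The $\chi^2$-divergence of $\PP_s$ from $\PP_0$ is $(1+s^2(\theta-1))^n-1$, so their total variation distance is at most $C\varepsilon$. Under $\PP_s$ the array is $(m_s,2K)$-regular, with $m_s=m/(1+s(\theta-1))\sim m$.

The function $\psi_s=\psi/(1+s\psi)$ is bounded, and it satisfies $\E_s\psi_s(X_t)=0$ and $\E_s[\psi_s(X_t)M_{tj}]=(\theta-1)/m$. Write $\tilde g_{t,j}$ for the variable $\tilde g_{\{j\}}$ attached to row $t$. By \eqref{bonf} with $k=1$ and Lemma~\ref{L31},
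\begin{equation}\label{deriv}
\frac{d}{ds}\E_s\varphi(\LC_n)=\sum_t\E_s\big[\varphi(\LC_n)\psi_s(X_t)\big]=\frac{\theta-1}m\,\E_s\sum_{t,j}\tilde g_{t,j}+O(nm^{-3/4}).
\end{equation}

Every $\tilde g_{t,j}$ is nonnegative. Suppose that $(t,j)$ lies strictly between two consecutive matches of a largest chain, in both coordinates. That chain avoids row $t$ and column $j$, and it can be extended by $(t,j)$. Hence $\tilde g_{t,j}=\one\{\LC_n\in I\}$. Apply Lemma~\ref{L42} below with $\eta=\rho/100$. With probability $1-o(1)$, a route of a largest chain has at least $cnm^{-1/2-3\eta}$ pieces, and each piece provides at least $cm^{1-8\eta}$ such cells. So \eqref{deriv} gives, uniformly in $s$ and $I$,
\[
\frac{d}{ds}\E_s\varphi(\LC_n)\ge cnm^{-1/2-11\eta}\big(\PP_0(\LC_n\in I)-C\varepsilon-o(1)\big).
\]
Integrating over $[0,\varepsilon/\sqrt n]$,
\[
\PP_0(\LC_n\in I)\le C\varepsilon+o(1)+\frac{C|I|\,m^{1/2+11\eta}}{\varepsilon\sqrt n}=C\varepsilon+o(1).
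\]
Letting $\varepsilon\to0$ proves the first assertion. The second follows by taking $\rho<\delta/3$, since $\sqrt{n/m}\ge n^{\delta/3}\cdot n^{1/3}m^{-1/6}$.
\end{proof}

\section{Proof of Theorem \ref{T6}}

In this section $M$ is $(m,K)$-regular and $n\le m^A$. An event holds \emph{with overwhelming probability} if, for every $\tau$, it fails with probability at most $C_\tau m^{-\tau}$, uniformly over such arrays. A \emph{block} is the product of an interval of rows and an interval of columns, and $L(Q)$ is the size of a largest chain in the block $Q$.

View a set $F$ of cells as the edge set of a bipartite graph on rows and columns. If this graph has $v$ non-isolated vertices, which form $u$ components, then
\begin{equation}\label{forest}
\PP(F\subset M)\le(K/m)^{v-u}.
\end{equation}
To see this, keep a spanning forest and integrate its leaves one at a time, using \eqref{reg}. Note also that distinct components depend on disjoint sets of variables, and so are independent.

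We begin with a law of large numbers that holds in all blocks at once.

\begin{lemma}\label{L41}
Let $\varepsilon,\eta\in(0,1)$. With overwhelming probability, the following hold for every block $Q$, where $a$ and $b$ denote its sides.

\textup{(i)} If $a,b\le m^{3/5}$, the number of matches in $Q$ differs from $ab/m$ by at most $m^\eta\sqrt{1+ab/m}$.

\textup{(ii)} $\big|L(Q)-2\sqrt{ab/m}\big|\le\varepsilon\sqrt{ab/m}+m^\eta\big(1+(a+b)m^{-3/5}\big)$.
\end{lemma}

\begin{proof}
Let $a,b\le m^{3/5}$, and let $S$ be the number of matches in $Q$. Expand $\E(S-ab/m)^{2k}$ as a sum over $2k$-tuples of cells. A term vanishes unless each component of its graph contains at least two entries of the tuple, so there are at most $k$ components. Deleting an edge lowers $v-u$ by at most one. By \eqref{forest}, each term is therefore at most $2^{2k}(K/m)^{v-u}$ in absolute value. A component with $l\ge2$ vertices can be placed in at most $ab\,m^{3(l-2)/5}$ ways, and so contributes a factor at most $Cab/m$. Thus
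\[
\E(S-ab/m)^{2k}\le C_k(1+ab/m)^k .
\]
Markov's inequality and a union bound over the at most $n^4$ blocks give (i).

Next, let $S'$ be the number of pairs of matches of $Q$ that share a row or a column. In the expansion of $\E(S')^k$, every component has $l\ge3$ vertices and contributes at most $m^{3l/5}(K/m)^{l-1}\le C$. Hence $\E(S')^k\le C_k$, and $S'\le m^\eta$ with overwhelming probability.

Call a match of $Q$ isolated if it belongs to no such pair, and let $s$ be the number of isolated matches. Then $S-2S'\le s\le S$, so that $|\sqrt s-\sqrt{ab/m}|\le Cm^\eta$ with overwhelming probability. The law of $M$ is invariant under permutations of the columns. Given $s$, the isolated matches therefore have the relative order of a uniform permutation of size $s$. The longest increasing subsequence of such a permutation differs from $2\sqrt s$ by more than $\varepsilon\sqrt s$ with probability at most $Ce^{-c\sqrt s}$ (see \cite{DZ}). We use this if $s\ge m^\eta$, and the trivial bound otherwise. With overwhelming probability, all blocks with $a,b\le m^{3/5}$ then satisfy
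\begin{equation}\label{small}
\big|L(Q)-2\sqrt{ab/m}\big|\le\varepsilon\sqrt{ab/m}+Cm^\eta .
\end{equation}

Now let $Q$ be arbitrary. An optimal path across $Q$ can be cut into at most $1+2(a+b)m^{-3/5}$ parts, with sides $a_l,b_l\le m^{3/5}$. Since $\sum_l\sqrt{a_lb_l}\le\sqrt{ab}$, \eqref{small} bounds $L(Q)$ from above. For the lower bound, let $k=\lceil(a+b)m^{-3/5}\rceil$, and place $k$ blocks with sides $\lfloor a/k\rfloor$ and $\lfloor b/k\rfloor$ along the diagonal of $Q$. Apply \eqref{small} to each, noting that $\sqrt{\lfloor a/k\rfloor\lfloor b/k\rfloor/m}\ge k^{-1}\sqrt{ab/m}-1$. This gives (ii) with $Cm^\eta$ in place of $m^\eta$, which suffices because $\eta$ is arbitrary.
\end{proof}

The next lemma shows that a nearly optimal route is nowhere very flat or very steep, and that it leaves room for additional matches. The \emph{sides} of a piece of a route are the two coordinates of its displacement.

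\begin{lemma}\label{L42}
Let $r\ge0$ and $0<\eta\le1/100$, assume that $n\ge m^{1/2+2\eta}$, and set $h=\lceil m^{1/2-4\eta}\rceil$. With overwhelming probability, every $r$-optimal route can be cut into consecutive pieces such that:

\textup{(i)} both sides of each piece lie in $[m^{1/2+\eta},m^{1/2+3\eta}]$;

\textup{(ii)} each piece contains two consecutive matches $(i,j)$ and $(i',j')$ of the chain with $i'-i>h$ and $j'-j>h$.
\end{lemma}

\begin{proof}
Define the integer $d_*\ge0$ by $m^{1/2+2\eta}\le n2^{-d_*}<2m^{1/2+2\eta}$. Since $d_*\le A\log_2m$, we can fix $\varepsilon=\varepsilon(A,\eta)>0$ so small that $\Gamma=(1-4\sqrt\varepsilon)^{-1}$ satisfies $\Gamma^{d_*}\le m^\eta/2$. We work on the event of Lemma~\ref{L41} for $\varepsilon$ and $\eta/2$.

Bisect the route $d_*$ times, each time cutting every piece at a lattice point that halves its $\ell^1$-length to within one. We claim that the sides of every piece of generation $d\le d_*$ are within a factor $\Gamma^d$ of $n2^{-d}$. For $d=d_*$, this gives (i).

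The claim is clear for $d=0$. Suppose it holds for a piece with sides $a$ and $b$, and set $\xi=\sqrt{ab/m}$. Then $\xi\ge m^\eta$ and $(a+b)m^{-3/5}\le2m^{\eta-1/10}\xi$. So the last error term in Lemma~\ref{L41}(ii) is $o(\xi)$, for the block spanned by the piece and for all its sub-blocks. The piece is within $r$ of optimal in its block, and hence carries at least $(2-\varepsilon-o(1))\xi$ matches. If its first half has sides $\alpha a$ and $\beta b$, we get
\[
(2-\varepsilon-o(1))\,\xi\le(2+\varepsilon)\,\xi\Big(\sqrt{\alpha\beta}+\sqrt{(1-\alpha)(1-\beta)}\Big).
\]
The last bracket is thus at least $1-\varepsilon$. Write $\alpha=\cos^2x$ and $\beta=\cos^2y$ with $x,y\in[0,\pi/2]$. The bracket equals $\cos(x-y)$, and so $|\alpha-\beta|\le|\sin(x-y)|\le\sqrt{2\varepsilon}$. Also $(\alpha a+\beta b)/(a+b)=1/2+o(1)$. Hence $\alpha$ and $\beta$ are both within $2\sqrt\varepsilon$ of $1/2$, which proves the claim for the two halves.

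We have also seen that each final piece carries at least $l=\lceil m^\eta\rceil$ matches. If (ii) fails, there is therefore a chain of $l$ matches in which every increment has both coordinates at most $m^{1/2+3\eta}$ and one coordinate at most $h$. Cells in distinct rows and columns are independent, so this has probability at most
\[
n^2\big(2hm^{1/2+3\eta}\big)^{l-1}m^{-l}\le n^2(3m^{-\eta})^{l-1}.
\]
This is smaller than any power of $m$.
\end{proof}

The idea of the remaining proof is as follows. Suppose that nearly optimal routes cross a line at many distant places. We choose $k$ of these places and plant a short chain at each, by resampling a few rows. In the new array the nearly optimal routes cross the line only near the chosen places, so the choice can essentially be read off from the new array. Since there were many choices, the original event must be unlikely. Some care is needed because a resampled row also acquires matches elsewhere.

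\begin{proof}[Proof of Theorem \ref{T6}]
We may assume that $\delta<1$ and that $n+1>m^{1/2+\delta}$. By a union bound, it is enough to treat one line. We take the line $\{i_0\}\times\{0,\dots,n\}$. The argument uses only independence, \eqref{reg} and the conclusions of the two lemmas above. These are symmetric in rows and columns, so it applies equally to the other family of lines.

\emph{Step 1: parameters and events.} Fix an integer $k\ge1$, and set in turn
\[
\nu=\lceil4A(k+4)\rceil,\qquad R=r+k\nu,\qquad \ell=2R+1,\qquad \eta=\frac{\delta}{100\,\ell},
\]
\[
h=\lceil m^{1/2-4\eta}\rceil,\qquad w=m^{1/2+3\eta},\qquad D=m^{1/2+6\eta}.
\]
Let $I$ be the set of rows within distance $w$ of $i_0$.

Call an array \emph{good} if the conclusion of Lemma~\ref{L42} holds for its $R$-optimal routes, and if every block with sides at most $3D$ contains at most $m^{13\eta}$ matches. By the two lemmas, $M$ is good with overwhelming probability. In a good array, at most $3m^{2\eta}$ pieces of an $R$-optimal route meet the rows of $I$, and they are consecutive. Therefore:
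\begin{equation}\label{narrow}
\parbox{0.8\textwidth}{the matches of an $R$-optimal chain in the rows of $I$ lie in an interval of at most $D$ columns.}
\end{equation}

Call an array \emph{exceptional} if there are two disjoint intervals $J,J'$ of at most $D$ columns, and $\nu$ rows of $I$ that each have a match in $J$ and a match in $J'$. Such $2\nu$ matches form a graph on $\nu$ rows and $b\le2\nu$ columns. Each component contains at least two columns, so there are at most $b/2$ components. By \eqref{forest},
\begin{equation}\label{exc}
\PP(M\text{ is exceptional})\le Cn^4\sum_{b\le2\nu}D^{\nu+b}m^{-\nu-b/2}\le Cn^4m^{-\nu/2+18\eta\nu}\le Cn^4m^{-\nu/4}\le Cn^{-k}.
\end{equation}

Let $\pi_{ij}=\E(M_{ij}\mid Y_j)$. For fixed $i$, these variables are independent, have mean $1/m$ and are at most $K/m$. By Hoeffding's inequality, with overwhelming probability,
\begin{equation}\label{mass}
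\sum_{j\in J}\pi_{ij}\ge\frac h{4\ell m}\quad\text{for every row $i$ and every interval $J$ of $\lfloor h/\ell\rfloor$ columns.}
\end{equation}

Let $\mathcal E$ be the event that $M$ is good, that \eqref{mass} holds, and that the line contains more than $m^{1/2+\delta}$ points of $N_r(M)$. We will show that
\begin{equation}\label{goal}
\PP(\mathcal E)\le Cm^{-k\delta/2}.
\end{equation}
As $k$ is arbitrary, this proves the theorem.

\emph{Step 2: there are many ways to plant.} On $\mathcal E$, select $H\ge m^{\delta-6\eta}/3$ points of $N_r(M)$ on the line, at mutual distances greater than $2D$. For each selected point $z$, take an $r$-optimal route through $z$, and let $\mathcal C_z$ be its chain. Apply Lemma~\ref{L42}(ii) to a piece containing $z$. It gives an $h\times h$ block $Q_z$ that lies strictly between two consecutive matches of $\mathcal C_z$, and within distance $w$ of $z$ in each coordinate. In particular, the rows of $Q_z$ belong to $I$. Let $J_z$ be its interval of columns. Inside $Q_z$, place $\ell$ blocks of side $\lfloor h/\ell\rfloor$ one after another along the diagonal. All these choices are made by fixed rules.

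Call a set $\Lambda$ of $k\ell$ cells \emph{admissible} if $\mathcal E$ holds and $\Lambda$ arises as follows. Choose $k$ of the $H$ points, and one cell in each of the corresponding $k\ell$ small blocks. The rows of these cells must be distinct, and none of them may be used by any of the $k$ chosen chains $\mathcal C_z$.

By \eqref{narrow}, each $\mathcal C_z$ uses at most $m^{13\eta}$ rows of $I$. So when the cells are chosen one at a time, at least $h/(2\ell)$ rows are available for each. With \eqref{mass} this gives, on $\mathcal E$,
\begin{equation}\label{many}
\sum_{\Lambda\text{ admissible}}\ \prod_{(i,j)\in\Lambda}\pi_{ij}\ \ge\ \binom Hk\Big(\frac{h^2}{8\ell^2m}\Big)^{k\ell}\ \ge\ c\,m^{k\delta-14\eta k\ell}.
\end{equation}

For each deterministic set $\Lambda$ of $k\ell$ cells in distinct rows, let $\widehat M_\Lambda$ be obtained from $M$ by independently resampling $X_i$ and $(U_{ij})_j$ for every row $i$ of $\Lambda$. Then $\widehat M_\Lambda$ has the law of $M$. Given all the original variables, the probability that $\Lambda\subset\widehat M_\Lambda$ is the product in \eqref{many}. Hence
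\begin{equation}\label{lower}
\sum_\Lambda\PP\big(\Lambda\text{ is admissible},\ \Lambda\subset\widehat M_\Lambda\big)\ge c\,m^{k\delta-14\eta k\ell}\,\PP(\mathcal E).
\end{equation}

\emph{Step 3: the planted cells can be located.} For any array $M'$, let $V(M')$ be the set of its matches in the rows of $I$ that belong to some $R$-optimal chain. Suppose that $\Lambda$ is admissible, that $\Lambda\subset\widehat M_\Lambda$, and that $\widehat M_\Lambda$ is good and not exceptional. We claim that
\begin{equation}\label{locate}
\Lambda\subset V(\widehat M_\Lambda)\qquad\text{and}\qquad|V(\widehat M_\Lambda)|\le km^{13\eta}.
\end{equation}

Write $L=L(M)$. For each chosen $z$, the chain $\mathcal C_z$ avoids the resampled rows. So $\mathcal C_z\cup(\Lambda\cap Q_z)$ is a chain of $\widehat M_\Lambda$, of size at least $L-r+\ell$.

Let $\mathcal C$ be any $R$-optimal chain of $\widehat M_\Lambda$, and let $J$ be the interval given for it by \eqref{narrow}. By the spacing of the selected points, $J$ meets at most one of the $k$ chosen intervals $J_z$. Each of the $\ell$ rows of $\Lambda\cap Q_z$ has a match in $J_z$. If $J\cap J_z=\emptyset$, then $\mathcal C$ uses fewer than $\nu$ of these rows, because $\widehat M_\Lambda$ is not exceptional. The matches of $\mathcal C$ outside the resampled rows form a chain of $M$. Consequently,
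\[
|\mathcal C|\le L+\ell+k\nu\ \text{ always},\qquad |\mathcal C|\le L+k\nu\ \text{ if $J$ meets no chosen $J_z$}.
\]

The first bound, applied to a largest chain, gives $L(\widehat M_\Lambda)\le L+\ell+k\nu$. Thus each chain $\mathcal C_z\cup(\Lambda\cap Q_z)$ is $R$-optimal, and $\Lambda\subset V(\widehat M_\Lambda)$. On the other hand,
\[
|\mathcal C|\ge L(\widehat M_\Lambda)-R\ge L-r+\ell-R=L+k\nu+1 ,
\]
so $J$ must meet a chosen $J_z$. Hence $V(\widehat M_\Lambda)$ is covered by $k$ blocks with sides at most $3D$. As $\widehat M_\Lambda$ is good, \eqref{locate} follows.

\emph{Step 4: counting.} Attach to every array $M'$ a family $\mathcal F(M')$ of sets of $k\ell$ cells, as follows.
\begin{itemize}
\item If $M'$ is not good, take all such sets. There are at most $n^{2k\ell}$ of them.
\item If $M'$ is good and exceptional, take the sets of $k\ell$ matches in the rows of $I$ whose columns are covered by $k$ intervals of length $h$. There are at most $n^k(km^{13\eta})^{k\ell}$ of them.
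\item If $M'$ is good and not exceptional, take the subsets of $V(M')$ of size $k\ell$ when $|V(M')|\le km^{13\eta}$, and no set otherwise.
\end{itemize}
By Step 3, if $\Lambda$ is admissible and $\Lambda\subset\widehat M_\Lambda$, then $\Lambda\in\mathcal F(\widehat M_\Lambda)$ in all three cases. Since $\widehat M_\Lambda$ has the law of $M$, the left-hand side of \eqref{lower} is at most
\[
\sum_\Lambda\PP\big(\Lambda\in\mathcal F(M)\big)\le\E|\mathcal F(M)|\le Cm^{13\eta k\ell}.
\]
The last inequality uses \eqref{exc} and the fact that $M$ is good with overwhelming probability. Therefore $\PP(\mathcal E)\le Cm^{-k\delta+27\eta k\ell}$. Since $27\eta\ell<\delta/2$, this is \eqref{goal}.
\end{proof}

\appendix
\section*{Appendix: Fluctuations for the Bernoulli matching model}
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{lemma}{0}

We use three published facts. First, by Sepp\"al\"ainen \cite{Se}, for fixed $q\in(0,1)$,
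\begin{equation}\label{sepp}
\frac{B_q(n,n)}n\longrightarrow\frac{2\sqrt q}{1+\sqrt q}\qquad\text{in probability}.
\end{equation}

Second, let $G_q(s)$ be the maximal weight of an up-right lattice path from $(1,1)$ to $(s,s)$, where the sites carry independent weights equal to $k\ge0$ with probability $(1-q)q^k$. Then, for integers $0\le l<n$,
\begin{equation}\label{ident}
\PP\big(B_q(n,n)\le l\big)=\PP\big(G_q(n-l)\le l\big).
\end{equation}
This is the identity of Basdevant and Gerin \cite{BG} for gaps $(1,1)$; see also \cite{PS}.

Third, if $q\to0$ and $s\sqrt q\to\infty$, then for every $x\in\mathbb R$,
\begin{equation}\label{dnv}
\PP\left(\frac{G_q(s)-2s\sqrt q/(1-\sqrt q)}{(s\sqrt q)^{1/3}}\le x\right)\longrightarrow F_2(x).
\end{equation}
The Tracy--Widom limit for fixed $q$ is due to Johansson \cite{Jo1}. Dauvergne, Nica and Vir\'ag \cite[Theorem 1.1]{DNV} proved it whenever the sides of the rectangle and its expected total weight tend to infinity, which includes \eqref{dnv}.

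\begin{lemma}\label{LA}
If $q\to0$ and $n\sqrt q\to\infty$, then for every $x\in\mathbb R$,
\[
\PP\left(\frac{B_q(n,n)-2n\sqrt q/(1+\sqrt q)}{(n\sqrt q)^{1/3}}\le x\right)\longrightarrow F_2(x).
\]
\end{lemma}

\begin{proof}
Let $l=\lfloor2n\sqrt q/(1+\sqrt q)+x(n\sqrt q)^{1/3}\rfloor$ and $s=n-l$. Then $s\sim n$, and
\[
l-\frac{2s\sqrt q}{1-\sqrt q}=\frac{1+\sqrt q}{1-\sqrt q}\left(l-\frac{2n\sqrt q}{1+\sqrt q}\right)=(x+o(1))(s\sqrt q)^{1/3}.
\]
The lemma follows from \eqref{ident}, \eqref{dnv} and the continuity of $F_2$.
\end{proof}

\end{document}
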